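\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools,enumitem}
\usepackage[many]{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{casetc}{Total curvature version}
\tcolorboxenvironment{casetc}{colback=blue!3!white,boxrule=0pt,breakable}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Haus}{\mathscr H}
\newcommand{\ms}{\Sigma}
\newcommand{\eps}{\varepsilon}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
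\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\diam}{diam}

\title[A sharp form of the Choi--Schoen theorem]{A sharp form of the Choi--Schoen compactness theorem through covering arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a closed three-manifold with positive Ricci curvature, we show that the curvature of a closed embedded minimal surface is at most exponential in its genus. This rate is optimal. It follows from a covering argument in the style of Song and of Cordero-Misteli--Franz, which bounds the curvature of an embedded minimal hypersurface exponentially in terms of its Morse index in ambient dimensions $3$ to $7$, and in terms of its total curvature in every dimension. An area bound is assumed only for the index estimate in dimension $7$.
\end{abstract}

\maketitle

\section{Introduction}

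In this paper we determine how fast the curvature of a closed embedded minimal surface can grow with its genus when the ambient manifold has positive Ricci curvature. We also prove corresponding estimates for hypersurfaces.

The question originates in the compactness theorem of Choi--Schoen \cite{CS}. Given a closed three-manifold $(M^3,g)$ with \emph{positive Ricci curvature} and an integer $\gamma$, they proved that there is a constant $C(M,g,\gamma)$ such that
\begin{equation}\label{eq:CS}
\max_\ms\abs{A^\ms}\le C(M,g,\gamma)
\end{equation}
for every closed embedded minimal surface $\ms\subset M$ of genus $\gamma$. For $3\le n+1\le7$, Sharp \cite{Sharp} proved the analogous result for hypersurfaces $\ms^n\subset M^{n+1}$ with bounded Morse index and area. Degenerations under these bounds were then described by Chodosh--Ketover--Maximo \cite{CKM} and Buzano--Sharp \cite{BS}. All these proofs pass to a limit with the genus or the index held bounded, so they do not say how the constant in \eqref{eq:CS} depends on $\gamma$.

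For \emph{integral and topological} quantities much more is known. In the setting of \eqref{eq:CS}, the area and the total curvature are at most linear in the genus by Choi--Wang \cite{CW}, and hence so is the index by Ejiri--Micallef \cite{EM}. Caniato \cite{Caniato} recently bounded the genus, the area and the total curvature linearly by the index. For $3\le n+1\le7$ and bounded area, Song \cite{Song} bounded the sum of the Betti numbers linearly by the index, and Cordero-Misteli--Franz \cite{CF} did the same for free boundary hypersurfaces.

None of these quantities detects the size of a neck, since a catenoid contributes the same genus, index and total curvature at every scale. To our knowledge, no rate of growth was known for the constant in \eqref{eq:CS} or for its analogue in \cite{Sharp}. We prove the following.

\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$ be a closed Riemannian manifold with positive Ricci curvature and $3\le n+1\le7$. Then every smooth, closed, embedded minimal hypersurface $\ms^n\subset M$ satisfies
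\begin{equation}\label{eq:index}
\max_\ms\abs{A^\ms}\le e^{C(1+\ind(\ms))}.
\end{equation}
Here $C$ depends only on $(M,g)$ if $n+1\le6$, and on $(M,g)$ and an upper bound for $\Haus^n(\ms)$ if $n+1=7$. For $n+1=3$ we also have
\begin{equation}\label{eq:genus}
\max_\ms\abs{A^\ms}\le e^{C(1+\genus(\ms))},
\end{equation}
with $C$ depending only on $(M,g)$.
\end{theorem}

\begin{remark}\label{rem:KY}
In dimension three, both estimates are sharp up to the value of $C$. For every large $m$, Kapouleas--Yang \cite{KY} constructed an embedded minimal surface of genus $m^2+1$ in the round $S^3$, resembling two copies of the Clifford torus joined by $m^2$ catenoidal bridges. The waists have radius comparable to $m^{-1}e^{-m^2/4\pi}$, so the curvature is exponentially large in the genus. The index is $O(m^2)$ by \cite{EM}.
\end{remark}

\begin{remark}
For $n+1=7$ the area enters only through the constant in the curvature estimate for stable hypersurfaces, Theorem~\ref{thm:CE}. Any area-independent version of that estimate removes it from Theorem~\ref{thm:main} as well.
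\end{remark}

By the Choi--Schoen theorem, the conformal classes of embedded minimal surfaces of genus $\gamma$ lie in a compact part of moduli space. From our estimate we obtain how close to the boundary of moduli space they can get.

\begin{corollary}\label{cor:systole}
Let $(M^3,g)$ be closed and simply connected, with positive Ricci curvature. There is $c=c(M,g)>0$ with the following property. If $\ms\subset M$ is a closed embedded minimal surface of genus $\gamma\ge2$, then every closed geodesic of the hyperbolic metric conformal to the induced metric has length at least $c/\gamma$.
\end{corollary}

The order $1/\gamma$ is attained by the surfaces of Remark~\ref{rem:KY}, whose bridges are essential annuli of modulus comparable to $\gamma$.

\subsection{Idea of the proof}
We use the covering method introduced in \cite{Song}, following its presentation in \cite{CF}. One works at the \emph{stability radius} $s_\ms(p)$, the largest radius for which $\ms$ is stable in the ball centered at $p$. At this scale the curvature is controlled, while disjoint balls that are slightly larger each contribute to the index. The stability balls cannot all be counted in this way, because arbitrarily many of them can be nested around a small neck. They can be counted once an \emph{almost conical region}, made of long annuli, has been removed.

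In \cite{Song,CF} the long annuli can be set aside, since their topology does not depend on their length. For us their length is the quantity to be estimated. Let $o$ be a minimum point of $s_\ms$ and let $\sigma=s_\ms(o)$. We must show that there are only $O(1+\ind(\ms))$ dyadic scales between $\sigma$ and $1$. To do so, we follow through these scales the quantity
\[
\theta(r)\approx\frac1r\cdot\bigl(\text{least distance between two sheets of $\ms$ on $\partial B(o,r)$}\bigr),
\]
truncated so that $\theta\le1$. We prove three facts.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item At the largest scale, $\theta\ge e^{-C(1+\ind(\ms))}$.
\item Going inwards through a long stable annulus, $\theta$ at least doubles.
\item Going inwards through any other scale, $\theta$ loses at most a constant factor, and one more constant factor for each disjoint unstable ball located at that scale.
\end{enumerate}
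The index bounds the total loss in (iii), and therefore also the number of gains in (ii). Since only annuli around the single point $o$ occur, we need the count of \cite{Song,CF} along just one branch of their tree of stability balls, and we prove it directly.

All three facts rest on a comparison principle. The square root of the distance between two nearby sheets is strictly superharmonic, by the computation underlying Frankel's theorem \cite{Frankel}. This takes the place of the positive Jacobi field that appears in the limit in \cite{Sharp}. As barriers we use products of distances to the centers of the unstable balls. They behave like moduli of polynomials whose degree is bounded by the index, and we bound them from below as in the classical minimum modulus estimates of Boutroux and Cartan. A comparison principle does not count sheets, which is why the area does not appear.

\subsection{Higher dimensional results}
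If stability is replaced by smallness of the total curvature, the argument works in every dimension.

\begin{theorem}\label{thm:total}
Let $(M^{n+1},g)$, $n\ge2$, be a closed Riemannian manifold with positive Ricci curvature. There is $C=C(M,g)$ such that every smooth, closed, embedded minimal hypersurface $\ms\subset M$ satisfies
\[
\max_\ms\abs{A^\ms}\le\exp\Bigl(C+C\int_\ms\abs{A^\ms}^n\,d\Haus^n\Bigr).
\]
\end{theorem}

\begin{casetc}
We prove Theorems~\ref{thm:main} and~\ref{thm:total} together. The few changes needed for the latter are given in shaded boxes.
\end{casetc}

\subsection{Structure of the article}
Sections~\ref{sec:notation}--\ref{sec:minimal} contain notation and preliminaries. Stability balls and the comparison principle are treated in Section~\ref{sec:stability}, and the parameters are fixed in Section~\ref{sec:setting}. Fact (ii) is proved in Section~\ref{sec:conical}, and facts (i) and (iii) in Section~\ref{sec:concentration}. We combine them in Section~\ref{sec:proof}.

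\section{Notation}\label{sec:notation}

Throughout, $(M^{n+1},g)$ is closed and connected, $n\ge2$, and $\Ric\ge\kappa g$ with $\kappa>0$. We write $d$ for its distance, $d_p=d(p,\cdot)$, $B(p,r)=\{d_p<r\}$ and $A(p,r,R)=\{r<d_p<R\}$. The volume of the unit ball of $\R^n$ is $\omega_n$.

The letter $\ms$ denotes a smooth, closed, embedded minimal hypersurface of $M$, possibly one-sided. Its intrinsic distance is $d_\ms$ and its second fundamental form is $A^\ms$. The genus of a nonorientable surface is its number of cross-caps.

The main constants are labelled as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|ll|ll|}
\hline
$C_{DF}$ & Distance Functions, Lemma~\ref{lem:delta} & $C_{TA}$ & Thin Annuli, Lemma~\ref{lem:thin}\\
$C_{CE}$ & Curvature Estimates, Theorem~\ref{thm:CE} & $C_{OS}$ & One Scale, Proposition~\ref{prop:onescale}\\
$c_{MP}$ & Marked Points, \eqref{eq:rhoP} & $C_{LS}$ & Largest Scale, Proposition~\ref{prop:top}\\
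\hline
\end{tabular}
\end{center}

\section{Preliminaries from differential geometry}\label{sec:diffgeo}

\subsection{Modified distance functions}
If $f$ is a smooth function on an open subset of $M$, the minimality of $\ms$ gives
\begin{equation}\label{eq:trace}
\Delta_\ms f=\operatorname{tr}_{T\ms}\Hess f=\Delta_Mf-\Hess f(\nu,\nu),
\end{equation}
where $\nu$ is a local unit normal. Our barriers are built from the following functions.

\begin{lemma}\label{lem:delta}
For every sufficiently small $\bar r>0$ there are $C_{DF}=C_{DF}(M,g,\bar r)\ge1$ and a smooth nondecreasing $\chi\colon[0,\infty)\to[0,1]$, with $\chi(r)=re^r$ for $r\le\bar r$, such that the following holds. For every $p\in M$, the function $\delta_p\coloneqq\chi(d_p)$ is smooth away from $p$ and satisfies, for every $\ms$,
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $d_p/C_{DF}\le\delta_p\le2d_p$ on $M$;
\item $\Delta_\ms\log\delta_p>0$ on $\ms\cap A(p,0,\bar r)$;
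\item $\Delta_\ms\log\delta_p\ge1/(2\delta_p)-C_{DF}$ on $\ms\setminus\{p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $2\bar r$ smaller than $1/10$ and than the injectivity radius. Choose $\chi$ constant on $[2\bar r,\infty)$ and with $\chi(r)\le re^r$. Then (i) holds.

Near $p$ we have $\Hess(d_p^2/2)=g+O(d_p^2)$, so \eqref{eq:trace} gives $\Delta_\ms(d_p^2/2)\ge2-Cd_p^2$ with $C=C(M,g)$. Hence, if $\bar r$ is small, on $\ms\cap A(p,0,\bar r)$ we have
\begin{align*}
\Delta_\ms(\log d_p+d_p)
&=\frac{\Delta_\ms(d_p^2/2)-2\abs{\nabla^\ms d_p}^2}{d_p^2}+\frac{\Delta_\ms(d_p^2/2)-\abs{\nabla^\ms d_p}^2}{d_p}\\
&\ge\frac1{d_p}-C(1+d_p)\ge\frac1{2\delta_p}.
\end{align*}
Outside $B(p,\bar r)$, both $1/\delta_p$ and $\Hess\log\delta_p$ are bounded. This proves (ii) and (iii).
\end{proof}

By (ii) and the maximum principle, no component of $\ms$ is contained in a ball of radius $\bar r$. We will also use that $\chi(r)/r$ is increasing on $(0,\bar r]$.

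\subsection{Spheres avoiding a finite set}

\begin{lemma}\label{lem:cartan}
Let $o\in M$, let $Q\subset M$ be finite and let $\lambda>0$. There is $r\in[\lambda,2\lambda]$ such that
\[
\prod_{p\in Q}d_p(x)\ge(\lambda/6)^{\abs Q}\qquad\text{whenever }d_o(x)=r.
\]
\end{lemma}

\begin{proof}
For any $b\in\R$, the mean of $r\mapsto\log\abs{r-b}$ on $[\lambda,2\lambda]$ is at least $\log(\lambda/2e)$, the value obtained when $b$ is the midpoint. So there is $r\in[\lambda,2\lambda]$ with $\prod_{p\in Q}\abs{r-d_o(p)}\ge(\lambda/2e)^{\abs Q}$. We conclude by the triangle inequality.
\end{proof}

\section{Preliminaries on minimal hypersurfaces}\label{sec:minimal}

\subsection{Stability and index}
The index $\ind(\ms)$ is the largest dimension of a space of normal vector fields on which the second variation of area is negative definite. An open set $U\subset M$ is called \emph{stable} if the second variation is nonnegative on normal fields with compact support in $\ms\cap U$, and \emph{unstable} otherwise. Open subsets and increasing unions of stable sets are stable, and every point has a stable neighborhood. Setting $I\coloneqq\ind(\ms)$, we have:
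\begin{equation}\label{eq:disjoint}
\text{a family of pairwise disjoint unstable open sets has at most $I$ members.}
\end{equation}

\subsection{Curvature estimates}

\begin{theorem}\label{thm:CE}
Let $3\le n+1\le7$ and let $\bar r$ be as in Lemma~\ref{lem:delta}. If $x\in\ms$, $r\le\bar r$ and $B(x,r)$ is stable, then $\abs{A^\ms}(x)\le C_{CE}/r$. The constant $C_{CE}$ depends only on $(M,g)$ if $n+1\le6$, and also on an upper bound for $\Haus^n(\ms)$ if $n+1=7$.
\end{theorem}

\begin{proof}
The ball is simply connected, so $\ms$ is two-sided in it. For $n=2$ the estimate is due to Schoen \cite{Schoen}. For $n=3,4,5$ it follows by the usual blow-up argument from the flatness of complete two-sided stable minimal immersions in $\R^{n+1}$, proved in \cite{CL}, \cite{CLMS} and \cite{Mazet} respectively. For $n=6$ it follows from \cite[Corollary~1]{SS} and the monotonicity formula.
\end{proof}

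\begin{casetc}
For every $n\ge2$ there are $\eps_0,\bar r,C_{CE}>0$, depending only on $(M,g)$, such that $\abs{A^\ms}(x)\le C_{CE}/r$ whenever $x\in\ms$, $r\le\bar r$ and $\int_{\ms\cap B(x,r)}\abs{A^\ms}^n\le\eps_0$. This is the $\eps$-regularity theorem of \cite{CS,Anderson}, which needs no area bound. To prove Theorem~\ref{thm:total}, we call $U$ stable if $\int_{\ms\cap U}\abs{A^\ms}^n\le\eps_0$, and we set $I\coloneqq\eps_0^{-1}\int_\ms\abs{A^\ms}^n$. With this convention, the properties of stable sets listed above, including \eqref{eq:disjoint}, and the curvature estimate hold in all dimensions.
\end{casetc}

\subsection{Regularity and eigenvalue estimates}
We recall three classical results.

\begin{theorem}[Allard \cite{Allard}]\label{thm:allard}
There is $\alpha=\alpha(M,g)>0$ with the following property. If $x\in\ms$, $r\le\alpha$ and $\Haus^n(\ms\cap B(x,r))\le(1+\alpha)\omega_nr^n$, then in normal coordinates $\ms\cap B(x,\alpha r)$ is a graph with gradient at most $1$, on which $\abs{A^\ms}\le1/(\alpha r)$.
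\end{theorem}

\begin{theorem}[Simons \cite{Simons}]\label{thm:simons}
If $2\le n\le6$, a nonempty minimal hypercone in $\R^{n+1}$ that is smooth, embedded and stable away from the origin is a hyperplane.
\end{theorem}

\begin{theorem}[Choi--Wang \cite{CW}, see also \cite{CS}]\label{thm:CW}
Let $n+1=3$. Then $\int_\ms\abs{A^\ms}^2\le C(1+\genus(\ms))$ with $C=C(M,g)$. If $M$ is simply connected, then $\ms$ is connected and orientable, and the first nonzero eigenvalue of its Laplacian is at least $\kappa/2$.
\end{theorem}

\section{Stability balls}\label{sec:stability}

From now on, $\bar r=\bar r(M,g)$ is fixed so that Lemma~\ref{lem:delta} and the curvature estimate hold.

\subsection{Stability radius}

\begin{definition}[cf. \cite{Song,CF}]
The \emph{stability radius} at $p\in M$ is
\[
s_\ms(p)\coloneqq\sup\{r\le\bar r: B(p,r)\text{ is stable}\}.
\]
\end{definition}

The function $s_\ms$ is positive. It is $1$-Lipschitz, because stability passes to open subsets. The ball $B(p,s_\ms(p))$ is stable, so
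\begin{equation}\label{eq:As}
\abs{A^\ms}\le C_{CE}/s_\ms\qquad\text{on }\ms.
\end{equation}
The next lemma shows that $s_\ms$ can be small only near a set of points whose number is bounded by the index.

\begin{lemma}\label{lem:points}
There is a set $P\subset M$ with $1\le\abs P\le1+I$ such that
\[
s_\ms(x)\ge\min\{\bar r/2,\ d(x,P)/3\}\qquad\text{for all }x\in M.
\]
\end{lemma}

\begin{proof}
If $s_\ms>\bar r/2$ everywhere, any single point will do. Otherwise, choose $p_1,p_2,\dots$ inductively, with $p_k$ a minimum point of $s_\ms$ on the compact set
\[
\{x: s_\ms(x)\le\bar r/2,\ d(x,p_i)\ge3s_\ms(x)\text{ for all }i<k\},
\]
as long as this set is nonempty. For $i<k$ we have $s_\ms(p_i)\le s_\ms(p_k)$ and $d(p_i,p_k)\ge3s_\ms(p_k)$. Thus the balls $B(p_i,\frac32s_\ms(p_i))$ are disjoint, and they are unstable by the definition of $s_\ms$. By \eqref{eq:disjoint}, the process stops after at most $I$ steps, and the chosen points form the required set.
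\end{proof}

\subsection{The gap between sheets}
Set $\rho\coloneqq\eps s_\ms$, where $\eps$ is given by the following lemma.

\begin{lemma}\label{lem:eps}
There is $\eps=\eps(M,g,C_{CE})\in(0,1/100)$ such that the following hold for every $x\in\ms$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item In normal coordinates at $x$, the set $\{y\in\ms:d_\ms(x,y)\le10\rho(x)\}$ lies in a piece of $\ms$ that is a graph with gradient at most $1$ over a ball of $T_x\ms$. Every point $y$ of this set satisfies $d_\ms(x,y)\le2d(x,y)$.
\item If $y\in\ms$ and $d(x,y)\le\rho(x)$, then a normal geodesic of length $\rho(x)$ starting at $y$ contains no focal point. Along it, the shape operators of the parallel hypersurfaces have norm at most $1/(2\rho(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B(x,s_\ms(x)/2)$ we have $s_\ms\ge s_\ms(x)/2$. Rescale the metric so that $\rho(x)=1$. This ball then has radius $1/(2\eps)$, on it $\abs{A^\ms}\le2C_{CE}\eps$ by \eqref{eq:As}, and the ambient curvature is $O(\eps^2)$. For small $\eps$, (i) is the standard graphical description of a hypersurface with small curvature, and (ii) follows from the Riccati equation.
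\end{proof}

\begin{definition}
The \emph{gap} at $x\in\ms$ is
\[
t(x)\coloneqq\min\Bigl\{\rho(x),\ \inf\{d(x,y):y\in\ms,\ d_\ms(x,y)\ge5\rho(x)\}\Bigr\}.
\]
We set $u\coloneqq\sqrt t$.
\end{definition}

The set $\{(x,y)\in\ms\times\ms:d_\ms(x,y)\ge5\rho(x)\}$ is compact and misses the diagonal. Since $\ms$ is embedded, it follows that $t$ is lower semicontinuous and has a positive minimum. By Lemma~\ref{lem:eps}(i),
\begin{equation}\label{eq:onesheet}
\ms\cap B(x,t(x))\text{ is contained in a single graph over }T_x\ms\text{ with gradient at most }1.
\end{equation}

\begin{lemma}\label{lem:super}
Let $x\in\ms$ satisfy $t(x)<\rho(x)$. Then there is a smooth function $v$ on a neighborhood of $x$ in $\ms$ such that $v\ge u$, $v(x)=u(x)$ and $\Delta_\ms v(x)\le-\frac\kappa2v(x)$.
\end{lemma}

\begin{proof}
Let $y$ attain the infimum defining $t(x)$. By Lemma~\ref{lem:eps}(i) we have $d_\ms(x,y)>10\rho(x)$. Hence the constraint $d_\ms(x',y')\ge5\rho(x')$ holds for all pairs $(x',y')$ in $\ms\times\ms$ near $(x,y)$. In particular, $y$ is a local minimum of $d_x$ on $\ms$, so the minimizing geodesic from $y$ to $x$ is normal to $\ms$ at $y$.

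By Lemma~\ref{lem:eps}(ii), every $x'\in M$ near $x$ can be written as $x'=\exp_{y'}(f(x')\nu(y'))$, where $y'\in\ms$ is near $y$, both $y'$ and $f$ depend smoothly on $x'$, and $f(x)=t(x)$. For $x'\in\ms$ near $x$ we get $t(x')\le d(x',y')\le f(x')$. We claim that $v=\sqrt f$ has the required properties.

Along the geodesic from $y$ to $x$, the mean curvature of the parallel hypersurfaces starts from $0$. By the Riccati equation its derivative is at most $-\kappa$. Hence $\Delta_Mf\le-\kappa f$ at $x$. Next, $\Hess f(\nabla f,\cdot)=0$, and the component of $\nu(x)$ orthogonal to the unit vector $\nabla f$ has length $\abs{\nabla^\ms f}$. So Lemma~\ref{lem:eps}(ii) gives $\abs{\Hess f(\nu,\nu)}\le\abs{\nabla^\ms f}^2/(2f)$ at $x$. By \eqref{eq:trace}, at $x$ we have
\[
\Delta_\ms\sqrt f=\frac1{2\sqrt f}\Bigl(\Delta_Mf-\Hess f(\nu,\nu)-\frac{\abs{\nabla^\ms f}^2}{2f}\Bigr)\le-\frac\kappa2\sqrt f.\qedhere
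\]
\end{proof}

\subsection{A comparison principle}

\begin{proposition}\label{prop:comparison}
Let $U\subset M$ be open, possibly $U=M$. Let $h$ be continuous on $\overline U$ and smooth on $U\cap\{h>0\}$. Assume that
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\Delta_\ms h>-\frac\kappa2h$ on $\ms\cap U\cap\{h>0\}$;
\item $h^2\le\rho$ on $\ms\cap U\cap\{h>0\}$;
\item $h\le u$ on $\ms\cap\partial U$.
\end{enumerate}
Then $h\le u$ on $\ms\cap\overline U$.
\end{proposition}

\begin{proof}
Otherwise, the upper semicontinuous function $\max\{h,0\}/u$ attains a maximum $m>1$ on $\ms\cap\overline U$. By (iii), it does so at a point $x\in U$. By (ii), $t(x)<h(x)^2\le\rho(x)$. With $v$ as in Lemma~\ref{lem:super}, we have $h\le mv$ near $x$, with equality at $x$. Therefore $\Delta_\ms h(x)\le m\Delta_\ms v(x)\le-\frac\kappa2h(x)$, which contradicts (i).
\end{proof}

Note that (i) holds whenever $h$ is subharmonic on $\ms\cap U\cap\{h>0\}$.

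\section{Setting and choice of parameters}\label{sec:setting}

In the rest of the paper, all constants depend only on $(M,g)$ and $C_{CE}$. Let $P$ be given by Lemma~\ref{lem:points} and let $N\coloneqq\abs P\le1+I$. With $c_{MP}\coloneqq\eps\min\{1/3,\ \bar r/(2\diam M)\}$, we have
\begin{equation}\label{eq:rhoP}
\rho\ge c_{MP}\,d(\cdot,P)\qquad\text{on }M.
\end{equation}

Let $o$ be a minimum point of $s_\ms$ and let $\sigma\coloneqq s_\ms(o)$. If $2\sigma\le r\le\bar r$, then $B(o,r)$ is unstable, so it meets $\ms$. As it contains no component of $\ms$, the sphere $\partial B(o,r)$ meets $\ms$ too. For these $r$ we define
\[
a(r)\coloneqq\min_{\ms\cap\partial B(o,r)}u,\qquad\theta(r)\coloneqq\frac{a(r)^2}r.
\]
On this sphere $t\le\rho\le\eps(\sigma+r)\le r$, and so
\begin{equation}\label{eq:theta1}
0<\theta(r)\le1.
\end{equation}

Finally, we fix a sequence of scales. For $k\ge0$ let $\lambda_k\coloneqq4^{-k}\bar r/8$, and set
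\[
P_0\coloneqq P,\qquad P_k\coloneqq P\cap A(o,\lambda_k/4,16\lambda_k)\ \text{ for }k\ge1,\qquad N_k\coloneqq\abs{P_k}.
\]
A point belongs to at most three of these annuli, hence
\begin{equation}\label{eq:sumN}
\sum_{k\ge1}N_k\le3N.
\end{equation}
By Lemma~\ref{lem:cartan}, we can choose $r_k\in[\lambda_k,2\lambda_k]$ such that
\begin{equation}\label{eq:goodsphere}
\prod_{p\in P_k}d_p\ge(\lambda_k/6)^{N_k}\qquad\text{on }\partial B(o,r_k).
\end{equation}

\section{The almost conical region}\label{sec:conical}

In our argument, the role of the almost conical region of \cite{Song,CF} is played by the long stable annuli centered at $o$. We show that $\theta$ grows when such an annulus is crossed inwards. We will use the following consequence of the definition of $s_\ms$: for $R\le\bar r$,
\begin{equation}\label{eq:rhoannulus}
\text{if }A(o,r/2,2R)\text{ is stable, then }\rho\ge\eps d_o/2\text{ on }A(o,r,R).
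\end{equation}

\subsection{Thinness of stable annuli}
The first step is to show that a long stable annulus around an unstable ball contains two sheets that are close to each other.

\begin{lemma}\label{lem:thin}
There is $C_{TA}\ge4$ such that, if $C_{TA}\sigma\le r\le\bar r/C_{TA}$ and $A(o,r/C_{TA},2r)$ is stable, then $\theta(r)<\eps/32$.
\end{lemma}

\begin{proof}
Suppose not. Then, for every large $j$, there are a hypersurface $\ms_j$, satisfying the curvature estimate with the same $C_{CE}$, and a radius $r$ such that $j\sigma\le r\le\bar r/j$, the annulus $A(o,r/j,2r)$ is stable, and $\theta(r)\ge\eps/32$. Here $o$, $\sigma$ and $r$ depend on $j$.

We first propagate the lower bound on the gap inwards. On the closure of $U=A(o,2r/j,r)$ consider
\[
h=\frac{\sqrt\eps}8\Bigl(\sqrt{\delta_o}-\sqrt{\chi(2r/j)}\Bigr).
\]
This function is subharmonic on $\ms_j$ by Lemma~\ref{lem:delta}(ii), and it vanishes on the inner sphere. Moreover, $h^2\le\eps d_o/32$. Thus $h^2\le\rho$ on $U$ by \eqref{eq:rhoannulus}, and $h\le a(r)$ on the outer sphere. Proposition~\ref{prop:comparison} gives $u\ge h$. Where $d_o\ge8r/j$ we have $\chi(2r/j)\le\delta_o/4$. Together with \eqref{eq:As} and \eqref{eq:rhoannulus}, this yields
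\begin{equation}\label{eq:scaleinv}
t\ge\frac{\eps\,d_o}{256}\quad\text{and}\quad\abs{A^{\ms_j}}\le\frac{2C_{CE}}{d_o}\qquad\text{on }\ms_j\cap A(o,8r/j,r).
\end{equation}

Now take normal coordinates at $o$ and rescale so that $r=1$. The metrics converge to the Euclidean one. By \eqref{eq:onesheet} and \eqref{eq:scaleinv}, there is $c>0$ such that, around each of its points $x$ with $8/j<\abs x<1$, the hypersurface $\ms_j$ is a single graph in $B(x,c\abs x)$ with scale invariant bounds. So a subsequence converges smoothly and with multiplicity one, on compact subsets of $B(0,1)\setminus\{0\}$, to a properly embedded stable minimal hypersurface $\ms_\infty$ with the same bounds.

In particular, the areas of $\ms_j\cap A(0,1/4,1/2)$ are bounded. Let $\varphi$ be a smooth function equal to $\abs x^2$ on $B(0,1/4)$ and constant outside $B(0,1/2)$. From $\int_{\ms_j}\Delta_{\ms_j}\varphi=0$ and \eqref{eq:trace}, the areas of $\ms_j\cap B(0,1/4)$ are bounded too. By the monotonicity formula no area concentrates at $0$. Hence $\ms_j\to\ms_\infty$ as varifolds in $B(0,1)$, and $\ms_\infty$ is stationary there. Since $\ms_j$ meets $B(o,2\sigma)$, there are points $x_j\in\ms_j$ with $x_j\to0$, and $0$ lies in the support of $\ms_\infty$.

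Let $\Gamma$ be a tangent cone of $\ms_\infty$ at $0$. By the scale invariant bounds, the convergence to $\Gamma$ is smooth and has multiplicity one away from the origin. So $\Gamma$ is smooth, embedded and stable there, and it is a hyperplane by Theorem~\ref{thm:simons}. Thus $\ms_\infty$ has density one at $0$. It follows that Theorem~\ref{thm:allard} applies to $\ms_j$ in $B(x_j,\tau)$, for some fixed $\tau>0$ and all large $j$.

Therefore, in a fixed ball around $0$, the rescaled $\ms_j$ are graphs with uniformly bounded gradient and curvature. By the Poincar\'e inequality, a smaller ball around $0$, with radius independent of $j$, is stable. This is a contradiction, because the rescaled stability radius at $o$ is at most $1/j$.
\end{proof}

\begin{casetc}
In this case $\int_{\ms_\infty}\abs{A^{\ms_\infty}}^n\le\eps_0$. This integral is scale invariant, so $\Gamma$ is totally geodesic away from $0$. Being embedded, it is a hyperplane, in any dimension. In the last paragraph, the uniform graphical bounds give a ball of fixed radius with total curvature at most $\eps_0$, and the contradiction is the same.
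\end{casetc}

\subsection{Growth of the relative gap}
The second step says that a small gap can grow outwards at most like the square of a logarithm.

\begin{lemma}\label{lem:log}
Let $2\sigma\le r<R\le\bar r$, and assume that $A(o,r/4,2R)$ is stable. Then
\[
\theta(r)\ge\min\Bigl\{\frac\eps{32},\ \frac{R/r}{4\log^2(4R/r)}\,\theta(R)\Bigr\}.
\]
\end{lemma}

\begin{proof}
On the closure of $U=A(o,r/2,R)$ consider
\[
h=b\log\frac{\delta_o}{\chi(r/2)},\qquad\text{where }b\coloneqq\min\Bigl\{\sqrt{\frac{\eps r}8},\ \frac{a(R)}{\log(4R/r)}\Bigr\}.
\]
Then $h$ is subharmonic on $\ms\cap U$, it vanishes on the inner sphere, and $0\le h\le b\log(4d_o/r)$. In particular, $h\le a(R)$ on the outer sphere. Since $\log^2y\le y$ for $y\ge1$, on $U$ we also have $h^2\le4b^2d_o/r\le\eps d_o/2\le\rho$, by \eqref{eq:rhoannulus}. Proposition~\ref{prop:comparison} gives $a(r)\ge b\log2\ge b/2$, which is the claim.
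\end{proof}

Fix an integer $L\ge1$ such that $4^L\ge C_{TA}$ and $y\ge8\log^2(4y)$ for all $y\ge4^L/2$. For $j\ge1$ define
\[
A_j\coloneqq A\bigl(o,\lambda_{(j+1)L},\,4\lambda_{(j-1)L}\bigr).
\]

\begin{proposition}\label{prop:gain}
If $j\ge1$, $\lambda_{(j+1)L}\ge\sigma$ and $A_j$ is stable, then $\theta(r_{jL})\ge2\,\theta(r_{(j-1)L})$.
\end{proposition}

\begin{proof}
Let $r=r_{jL}$ and $R=r_{(j-1)L}$. Then $C_{TA}\sigma\le r\le\bar r/C_{TA}$ and $R/r\ge4^L/2$. Moreover, $A_j$ contains both $A(o,r/C_{TA},2r)$ and $A(o,r/4,2R)$. By Lemma~\ref{lem:log} and the choice of $L$, we have $\theta(r)\ge\min\{\eps/32,2\theta(R)\}$. By Lemma~\ref{lem:thin}, we have $\theta(r)<\eps/32$. The conclusion follows.
\end{proof}

\section{The concentration region}\label{sec:concentration}

We now estimate $\theta$ at scales where $\ms$ may be unstable. Here the only lower bound for $\rho$ that we use is \eqref{eq:rhoP}, so our barriers have to be nonpositive on $P$.

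\subsection{Crossing one scale}

\begin{proposition}\label{prop:onescale}
There is $C_{OS}>0$ such that, for every $k\ge1$ with $\lambda_k\ge2\sigma$,
\[
\theta(r_k)\ge e^{-C_{OS}(1+N_k)}\,\theta(r_{k-1}).
\]
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_k$ and $U=A(o,\lambda/2,r_{k-1})$. Since $4\lambda\le r_{k-1}\le8\lambda$, the sphere $\partial B(o,r_k)$ lies in $U$. Define
\[
m\coloneqq9N_k+1,\qquad q\coloneqq\frac{\chi(\lambda/2)}{16\lambda}\ge\frac1{32},\qquad F\coloneqq\Bigl(\frac{\delta_o}{16\lambda}\Bigr)^m\prod_{p\in P_k}\frac{\delta_p}{48\lambda}.
\]
On $\overline U$ we have $d_o\le8\lambda$, and $d_p\le24\lambda<\bar r$ for all $p\in P_k$. So each factor of $F$ is at most $1$. By Lemma~\ref{lem:delta}(ii), $\log F$ is subharmonic on $\ms\cap U\cap\{F>0\}$, and hence so is $F$.

On the inner boundary of $U$ we have $F\le q^m$. On $\partial B(o,r_k)$ we have $\delta_o\ge2\chi(\lambda/2)$ and $\delta_p\ge d_p$ for $p\in P_k$. Thus \eqref{eq:goodsphere} gives
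\begin{equation}\label{eq:Flower}
F\ge(2q)^m\,288^{-N_k}\ge2q^m\qquad\text{on }\partial B(o,r_k).
\end{equation}
The points of $P\setminus P_k$ have distance at least $\lambda/4$ from $U$. Therefore, for $x\in U$,
\begin{equation}\label{eq:Fupper}
\lambda F(x)\le\min\{\lambda,\ d(x,P_k)\}\le4\,d(x,P),
\end{equation}
with the convention $d(x,\emptyset)=\infty$.

We apply Proposition~\ref{prop:comparison} to
\[
h=\sqrt{c_{MP}/32}\;a(r_{k-1})\,(F-q^m).
\]
This function is subharmonic where it is positive. It is nonpositive on the inner sphere and at most $a(r_{k-1})$ on the outer one. By \eqref{eq:theta1} we have $a(r_{k-1})^2\le8\lambda$. So, where $h>0$, \eqref{eq:Fupper} and \eqref{eq:rhoP} give
\[
h^2\le\frac{c_{MP}}4\,\lambda F\le c_{MP}\,d(\cdot,P)\le\rho.
\]
Hence $u\ge h$ on $\ms\cap U$. By \eqref{eq:Flower}, we obtain
\[
a(r_k)^2\ge c_{MP}\,32^{-2m-1}a(r_{k-1})^2.
\]
As $r_k\le r_{k-1}$ and $m=9N_k+1$, the proposition follows.
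\end{proof}

\subsection{The largest scale}
At the largest scale we have no boundary values to start from, and we need a barrier on all of $M$. Such a barrier is not subharmonic, and we use the positive lower bound for the Ricci curvature to absorb the error.

\begin{proposition}\label{prop:top}
There is $C_{LS}>0$ such that $\theta(r_0)\ge e^{-C_{LS}N}$ whenever $\lambda_0\ge2\sigma$.
\end{proposition}

\begin{proof}
Let $\Phi\coloneqq-\sum_{p\in P}\log\delta_p$. This is a sum of nonnegative terms, and it equals $+\infty$ on $P$. By Lemma~\ref{lem:delta}(iii) and the inequality between the arithmetic and geometric means, on $\ms\setminus P$ we have
\begin{equation}\label{eq:Phi}
\Delta_\ms\Phi\le C_{DF}N-\frac12\sum_{p\in P}\frac1{\delta_p}\le N\Bigl(C_{DF}-\frac12e^{\Phi/N}\Bigr).
\end{equation}
By \eqref{eq:goodsphere} and Lemma~\ref{lem:delta}(i), we have $\Phi\le N\log(6C_{DF}/\lambda_0)$ on $\partial B(o,r_0)$. Define
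\[
T\coloneqq N\Bigl(2\log\frac{6C_{DF}}{\lambda_0}+\log(2C_{DF})+\frac{3C_{DF}}\kappa\Bigr),\qquad
h\coloneqq\sqrt{\frac{c_{MP}}2}\;e^{-T/2}\max\Bigl\{1-\frac\Phi T,\,0\Bigr\}.
\]
The function $h$ is continuous on $M$. We check the hypotheses of Proposition~\ref{prop:comparison} with $U=M$.

Where $h>0$, every $\delta_p$ exceeds $e^{-T}$, so $d(\cdot,P)\ge e^{-T}/2$. Hence $h^2\le\rho$ by \eqref{eq:rhoP}. At the same points of $\ms$,
\[
\frac{\Delta_\ms h}h=-\frac{\Delta_\ms\Phi}{T-\Phi}.
\]
If $\Phi\ge N\log(2C_{DF})$, this is nonnegative by \eqref{eq:Phi}. Otherwise, $T-\Phi\ge3C_{DF}N/\kappa$ and $\Delta_\ms\Phi\le C_{DF}N$, so it is at least $-\kappa/3$.

We conclude that $u\ge h$ on $\ms$. Since $\Phi\le T/2$ on $\partial B(o,r_0)$ and $r_0\le1$, we get $\theta(r_0)\ge c_{MP}e^{-T}/8$. This proves the proposition, because $N\ge1$ and $T/N$ is a constant.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

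\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:total}]
We claim that
\begin{equation}\label{eq:sigma}
\sigma=\min_Ms_\ms\ge e^{-C(1+I)},\qquad\text{with }C=C(M,g,C_{CE}).
\end{equation}
This is clear if $\sigma>\lambda_{2L}$. Otherwise, let $J\ge1$ be the largest integer with $\lambda_{(J+1)L}\ge\sigma$. Note that $\lambda_k\ge2\sigma$ for all $k\le JL$.

The annuli $A_j$ and $A_{j'}$ are disjoint when $\abs{j-j'}\ge3$. So, by \eqref{eq:disjoint}, at most $3I$ of the annuli $A_1,\dots,A_J$ are unstable. If $A_j$ is stable, we pass from $r_{(j-1)L}$ to $r_{jL}$ by Proposition~\ref{prop:gain}. If it is unstable, we do so by applying Proposition~\ref{prop:onescale} $L$ times. Starting from Proposition~\ref{prop:top}, and using \eqref{eq:theta1} and \eqref{eq:sumN}, we obtain
\[
1\ge\theta(r_{JL})\ge2^{J-3I}\,e^{-C_{OS}(3LI+3N)}\,e^{-C_{LS}N}.
\]
Since $N\le1+I$, it follows that
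\[
J\le\Bigl(3+\frac{3C_{OS}(L+1)+C_{LS}}{\log2}\Bigr)(1+I).
\]
By the maximality of $J$ we have $\sigma>\lambda_{(J+2)L}=4^{-(J+2)L}\bar r/8$, which proves \eqref{eq:sigma}.

By \eqref{eq:As}, we now have $\max_\ms\abs{A^\ms}\le C_{CE}e^{C(1+I)}$. With $I=\ind(\ms)$, this gives \eqref{eq:index} after enlarging $C$. With $I=\eps_0^{-1}\int_\ms\abs{A^\ms}^n$, it gives Theorem~\ref{thm:total}. Finally, \eqref{eq:genus} follows from Theorem~\ref{thm:total} and Theorem~\ref{thm:CW}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:systole}]
In this proof, $C$ denotes various constants depending only on $(M,g)$. By the total curvature version of \eqref{eq:sigma} and by Theorem~\ref{thm:CW}, we have $\rho\ge e^{-C\gamma}$. So Lemma~\ref{lem:eps}(i) shows that every noncontractible loop in $\ms$ has length at least $e^{-C\gamma}$ in the induced metric. We also use the isoperimetric inequality of Hoffman--Spruck \cite{HS}: there is $v_0=v_0(M,g)>0$ such that every domain $D\subset\ms$ with area at most $v_0$ satisfies $\Haus^2(D)\le C\Haus^1(\partial D)^2$.

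By a \emph{cylinder} we mean a conformally embedded product of an interval and $\R/2\pi\mathbb Z$ whose core curve is noncontractible in $\ms$. Its \emph{length} is the length of the interval. Consider a cylinder over $[-T,T]$. Let $v(\tau)$ be the area of the part over $[-\tau,\tau]$, and let $\ell(\tau)$ be the length of the boundary of this part. By the Cauchy--Schwarz inequality, $\ell^2\le4\pi v'$. Therefore $v(1)\ge e^{-C\gamma}$, and $v\le Cv'$ as long as $v\le v_0$. So there is $T_0\le C\gamma$ such that every cylinder of length at least $2T_0$ has area at least $v_0$.

Now take a cylinder of length $12T$ with $T\ge T_0$, and cut it into six equal parts. Let $\varphi_1$ be equal to $1$ on the second part, decrease linearly to $0$ across the first and third parts, and vanish elsewhere. Define $\varphi_2$ in the same way using the last three parts. These two functions are nonzero on disjoint sets. Each has Dirichlet energy $2\pi/T$ and squared $L^2$ norm at least $v_0$. By the min-max principle and Theorem~\ref{thm:CW}, we get $\kappa/2\le2\pi/(v_0T)$. Hence every cylinder has length at most $12\max\{T_0,4\pi/(\kappa v_0)\}\le C\gamma$.

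The shortest closed geodesic of the hyperbolic metric is simple. If its length is $l\le1$, the collar lemma provides a cylinder of length at least $c/l$ around it, for a universal $c>0$. Thus $l\ge c/(C\gamma)$, as required.
\end{proof}

\end{document}
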